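# Counting maps uniformly in the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit asymptotic equivalent, with its constant, for the number of rooted $d$-angulations of genus $g$ with $n$ edges. It holds as $g\to\infty$, uniformly in $n$, for every $d\ge3$, with or without the bipartite condition. In particular it counts triangulations, 4-valent maps and all rooted maps. For genus proportional to size, such numbers were known at best up to a factor $e^{o(n)}$. We deduce the one-instanton formula for the large-order behaviour of the topological expansion of the corresponding matrix models.

## 1. Introduction

Fix $d\ge3$. A *$d$-angulation* is a map on a closed oriented surface with all faces of degree $d$. Loops and multiple edges are allowed. We treat two families:

* $\kappa=1$: all $d$-angulations, or dually all $d$-valent maps;
* $\kappa=2$, $d$ even: bipartite $d$-angulations.

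Let $\mathcal M(n,g)$ count the rooted maps of the family with $n$ edges and genus $g$, where $2n/d\in\mathbb N$. Put
$$m=\frac d{d-2},\qquad \nu=\frac{\kappa}{d-2},\qquad v=\frac nm+2-2g .$$
Then $v$ is the number of vertices. The free energy is
$$F(x,\varepsilon)=\sum_gF_g(x)\varepsilon^{2g}=\sum_{n,g}\frac{\kappa\,\mathcal M(n,g)}{2n}\,x^v\varepsilon^{2g}.$$
For $(d,\kappa)=(4,1)$, the numbers studied by Bleher, Gharakhloo and McLaughlin [BGM] are $\mathscr N_j(g)=4^{j-1}(j-1)!\,\mathcal M(2j,g)$. For $(d,\kappa)=(4,2)$, $\mathcal M(2j,g)$ is the number of all rooted maps of genus $g$ with $j$ edges.

### Previous results

* **Fixed genus.** The asymptotics go back to Bender–Canfield [BC] and Gao [G1]. See [BGM] for 4-valent maps and [BGH, GXYZ] for recent work.
* **Genus proportional to size.** Budzinski and Louf [BL1, BL2] counted triangulations and bipartite maps up to a factor $e^{o(n)}$.
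* **Nearly maximal genus.** The typical range $v\approx\log n$ of a random gluing was described by Gamburd [Ga] and Chmutov–Pittel [CP]. Gao [G2] found an equivalent for triangulations when $v/\log n$ stays in a compact subset of $(0,2)$.
* **Other models.** Equivalents in all regimes are known for one-face maps, which obey a linear recurrence [EFLW], and for Weil–Petersson volumes [W+].
* **Large order of $F_g(x)$.** Mariño, Schiappa and Weiss [MSW], following David [D], predicted it by instanton calculus. Factorial upper bounds for topological recursion are proved in [BEG].

### New results

For $\kappa=1$, let $R_0,S_0\in x\,\mathbb R[[x]]$ solve the planar string equations
$$R_0=x+[z^{-1}]\mathsf q^{d-1},\qquad S_0=[z^0]\mathsf q^{d-1},\qquad \mathsf q=z+S_0+R_0/z. \tag{1}$$
Let $x_c$ be the radius of convergence of $R_0$. For $0<x<x_c$, let $y(x)$ be the positive root of
$$\Theta(x,y):=\sum_{i=0}^{d-2}y^{d-2-i}\,[z^0]\mathsf q^i=1 .$$
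For $\kappa=2$, replace $(R_0,S_0,y)$ by $(R_0^2,2R_0,y^2)$. In both cases define $\gamma,p,\sigma>0$ by
$$\gamma^2=R_0,\qquad y=S_0+2\gamma\cosh\tfrac p2,\qquad \sigma=2\gamma\sinh\tfrac p2, \tag{2}$$
and put
$$A(x)=\int_x^{x_c}p,\qquad B(x)=\frac1{2\pi^{3/2}}\Big(\frac{R_0|y'|}{\sigma^3}\Big)^{1/2},\qquad \chi(x)=x\Big(\frac{xp}{A}\Big)' .$$
We show below that $xp/A$ increases from $0$ to $\infty$. Finally, let $\operatorname{st}(t)=\sqrt{2\pi t}\,(t/e)^t/\Gamma(t+1)$.

**Theorem 1.** *Let $\phi=v+1-\kappa$, and let $x$ solve $xp(x)/A(x)=\phi/(2g)$. As $g\to\infty$, uniformly over all $n$ with $v\ge\kappa$,*
$$\boxed{\;\mathcal M(n,g)\sim\frac{2n(d-2)}{\kappa^2}\;\frac{B(x)\,\Gamma(2g-\frac52)}{A(x)^{2g-5/2}\;x^{v}\,\sqrt{4\pi g\,\chi(x)}}\;\operatorname{st}(\phi)\,\operatorname{st}\!\Big(\frac{\phi}{p(x)}\Big)^{\kappa}.\;}$$

There are no maps with $v<\kappa$, so this covers everything outside the classical regime of bounded genus. When $g/n$ stays in a compact subset of $(0,\frac1{2m})$, the formula takes the form $C(g/n)\,n^{2g-5/2}e^{nI(g/n)}$ with explicit functions $C$ and $I$.

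**Theorem 2.** *For every $x\in(0,x_c)$, as $g\to\infty$,*
$$F_g(x)\sim\iota\,B(x)\,\Gamma(2g-\tfrac52)\,A(x)^{5/2-2g},$$
*where $\iota=2$ if $\kappa=1$ and $d$ is even, and $\iota=1$ otherwise.*

This is the leading-order prediction of [MSW], with $\iota$ the number of dominant instantons.

The classical cases are elementary.

* **Triangulations.** Here $x=\frac12t(1-t)(1-2t)$ with $0<t<\frac{3-\sqrt3}6$, and $\sigma^2=1-6t+6t^2$. Then
$$\cosh\tfrac p2=\frac{1-2t}{\sqrt{2t(1-t)}},\qquad A=\frac\sigma6-xp,\qquad B=\frac{\sqrt{t(1-t)}}{2\pi^{3/2}\sigma^{5/2}}.$$
* **4-valent maps.** Here $x=t-3t^2$ with $0<t<\frac16$. Then
$$\cosh p=\frac{1-4t}{2t},\qquad A=\frac{\sqrt{(1-2t)(1-6t)}}4-xp,\qquad B=\frac{t^{1/2}(1-2t)^{-1/4}}{2\pi^{3/2}(1-6t)^{5/4}}.$$
* **All rooted maps.** Take the same $x$, double $p$ and $A$, and multiply $B$ by $\sqrt{2t/(1-2t)}$.

### Method

One Toda flow gives a nonlinear recursion with nonnegative coefficients. We turn the instanton of [D, MSW] into an approximate solution of its linearisation, with errors controlled in every regime. A maximum principle shows that the true and approximate solutions are asymptotically proportional. The total number of polygon gluings then fixes the constant.

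The guess-and-compare strategy is related to the random walk method of [EFLW]. Toda equations are a standard tool in map enumeration; see [BGM, GXYZ].

Constants $c,C>0$, including those implicit in $\lesssim$ and $\asymp$, never depend on the size or the genus.

## 2. The recursion and the planar solution

Write $\partial=\partial_x$ and
$$\mathcal E=x\partial+\varepsilon\partial_\varepsilon,\qquad \mu=\cosh\tfrac{\varepsilon\partial}2,\qquad D=\tfrac2\varepsilon\sinh\tfrac{\varepsilon\partial}2 .$$
For a series $Z$, let $Z_g=[\varepsilon^{2g}]Z$ and $Z_+=Z-Z_0$.

**Lemma 3.** *There are series $R=x^\kappa U$ and $S$ in $x,\varepsilon^2$, with nonnegative coefficients and planar parts $R_0,S_0$, such that*
$$(m\mathcal E+\kappa)U=U\cdot DT,\qquad (m\mathcal E-\nu)S=D(R\Sigma). \tag{3}$$
*Here $(T,\Sigma)=(\mu R+\frac12S^2,\ \mu S)$ if $\kappa=1$, and $(T,\Sigma)=(S,1)$ if $\kappa=2$. With $\hat n=m(\mathcal E-2)$,*
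$$\hat n(\hat n+1)F+\frac{\kappa x^2}2=\begin{cases}R\,\big(\frac12\cosh(\varepsilon\partial)R+(\mu S)^2\big),&\kappa=1,\\ R,&\kappa=2.\end{cases} \tag{4}$$
*Define the size of $x^f\varepsilon^h$ to be $f+h$ in $U$ and $f+h-\kappa/2$ in $S$. Only sizes in $(\frac d2-1)\mathbb Z$ occur.*

*Proof.* Consider the formal unitary ensemble of $\mathsf N\times\mathsf N$ matrices $\mathsf M$ with weight
$$\exp\Big(-\frac1\varepsilon\Big[(1-\tau)\frac\kappa2t^{2/\kappa}-\frac\kappa dt^{d/\kappa}\Big]\Big),$$
on $\mathbb R$ if $\kappa=1$ and on $\mathbb R_+$ if $\kappa=2$. Put $x=\mathsf N\varepsilon$. By Wick's formula [BIZ], the normalised log-partition function is $F/\varepsilon^2$, with an extra weight $(1-\tau)^{-1}$ per edge.

Let $\mathsf h_{\mathsf N}$, $\mathsf R_{\mathsf N}$, $\mathsf S_{\mathsf N}$ be the norms and recurrence coefficients of the monic orthogonal polynomials. Then $\mathsf R_{\mathsf N}=R(x)$ and $\mathsf S_{\mathsf N}=S(x+\varepsilon/2)$, where
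$$R=(1-\tau)^{-\kappa}x^\kappa e^{D^2F},\qquad S=DG,\qquad G=\varepsilon\,\mathbb E\operatorname{tr}\mathsf M .$$
The series $G$ counts maps with one extra face of degree $\kappa$. This gives positivity and the claim on sizes. By Euler's formula, $\partial_\tau$ at $\tau=0$ acts as $m\mathcal E+\kappa$ on $U$ and as $m\mathcal E-\nu$ on $S$.

Let $\mathsf J$ be the symmetric Jacobi matrix. We have $\varepsilon\partial_\tau\log\mathsf h_{\mathsf N}=\frac\kappa2(\mathsf J^{2/\kappa})_{\mathsf N\mathsf N}$, and
$$\operatorname{Cov}(\operatorname{tr}\mathsf M^a,\operatorname{tr}\mathsf M^b)=\sum_{i<\mathsf N\le j}(\mathsf J^a)_{ij}(\mathsf J^b)_{ij}.$$
The first identity gives $\partial_\tau\log R=DT$. The second gives $\partial_\tau G=R\Sigma$ for $(a,b)=(1,2/\kappa)$, and (4) for $a=b=2/\kappa$. Each order of these identities is polynomial in $\mathsf N$, so they hold identically in $x$.

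For $\kappa=1$, equations (1) are the classical planar limit. For even $d$, planar $d$-angulations are bipartite, so passing to $\kappa=2$ doubles $F_0$. It therefore squares $R_0=x^\kappa e^{F_0''}$ and doubles $T_0=(\hat nF_0+\kappa x^2/2)'$, as claimed. ∎

If $\kappa=1$ and $d$ is even, then $S=0$, and the $S$-component is to be omitted throughout.

Put $\delta=1-x/x_c$. Let $\Pi=d-2$ for odd $d$ and $\Pi=(d-2)/2$ for even $d$. Divided by their leading monomials, $R_0$ and $S_0$ are series in $x^\Pi$ with positive coefficients. They come from the positive, irreducible, nonlinear system (1). By the Drmota–Lalley–Woods theorem [FS, Thm VII.6], they are analytic in a $\Delta$-domain in $x^\Pi$. Near $x_c$ they are analytic in $\sqrt\delta$, with a negative coefficient of $\sqrt\delta$.

A *planar series* is a nonzero polynomial $\mathsf c$ in $x$, $U_0-1$, $S_0$ with nonnegative coefficients. Its Taylor coefficients satisfy $\mathsf c_a\lesssim x_c^{-a}(1+a)^{-3/2}$.

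Set $(\alpha,s)=(1,S_0)$ if $\kappa=1$ and $(\alpha,s)=(0,1)$ if $\kappa=2$. Let $y_0=S_0+2\gamma$. Then $T_0'=\alpha R_0'+sS_0'$, and (3) at $\varepsilon=0$ gives
$$(mx\partial-2\nu)R_0=R_0T_0',\qquad (mx\partial-\nu)S_0=(R_0s)',\qquad (mx-\alpha R_0-\gamma s)\,y_0'=\nu y_0. \tag{5}$$
Define
$$H(x,p)=\alpha R_0\sinh p+2\gamma s\sinh\tfrac p2,\qquad Q=\frac2{\sigma|y'|},\qquad \xi=H_p-mx .$$

**Lemma 4.**

1. *$m(A+xp)=H$ and $\xi=\nu y\sigma Q/2=-\nu y/y'$.*
2. *The functions $y,\sigma,Q$ and $p+\kappa\log x$ are analytic at $0$, with values $1,1,1/\nu$ and $0$. Also $A_0:=A(0)=\kappa/(2m)$.*
3. *Near $x_c$, the functions $y$, $p\delta^{-1/4}$, $Q\delta^{-1/4}$ and $A\delta^{-5/4}$ are analytic in $\sqrt\delta$ and positive.*
4. *$\chi>0$.*

*Proof.* Let $\kappa=1$. For the moment treat $y\ge y_0$ as an independent variable, with $p,\sigma$ given by (2). Put $V'(y)=y-y^{d-1}$. Then
$$1-\Theta=[z^0]\frac{V'(y)-V'(\mathsf q)}{y-\mathsf q},\qquad [z^0]\frac1{y-\mathsf q}=\frac1\sigma .$$
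So (1) gives $(1-\Theta)\sigma=V'(y)-2x/y+O(y^{-2})$. Let $\mathcal A(x,y)=\int_{y_0}^y(1-\Theta)\sigma$. We claim that
$$\mathcal A_x=-p,\qquad H=m(\mathcal A+xp)-\nu y\mathcal A_y. \tag{6}$$
In each identity both sides vanish at $y_0$. Use $p_y=2/\sigma$ and $H=(y+S_0)\sigma/2$. The $y$-derivative of the difference of the two sides is a polynomial divided by $\sigma$, and it is $O(y^{-2})$. Hence it is zero.

Letting $y\to y_0$ in $\mathcal A_{xy}=-2/\sigma$ gives
$$1-\Theta(x,y_0)=\frac1{\gamma y_0'}\asymp\sqrt\delta .$$
Thus $y(x)>y_0$, and $y(x)-y_0\asymp\sqrt\delta$. At $y=y(x)$ we have $\mathcal A_y=0$ and $\mathcal A=A$. Also $y'=2/(\sigma\mathcal A_{yy})<0$, so $Q=-\mathcal A_{yy}=\Theta_y\sigma$.

Now (6) and its $y$-derivative give part 1. The implicit function theorem gives parts 2 and 3. For $\kappa=2$, use $2\mathcal A(x,\sqrt y)$ in place of $\mathcal A$. This doubles $p$, $A$ and $H$, and preserves (6).

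For part 4 we may take $\kappa=1$. Then $\Theta$ is a polynomial with nonnegative coefficients in $S_0,\gamma,\cosh\frac p2$, so it is log-convex in $(\log x,p)$. The set $\{\Theta\le1\}$ is therefore convex, and $p(x)$ is concave in $\log x$.

So $q=xp$ is log-concave in $\log x$. Let a dot denote $d/d\log x$. Then $\dot q/q$ decreases to $-\infty$, and
$$-q(x)=\int_x^{x_c}\frac{\dot q}q\,q\;d\log x<\frac{\dot q}{q}(x)\,A(x).$$
This says that $\chi=(q/A)(\dot q/q+q/A)$ is positive. ∎

## 3. A calculus for coefficient arrays

An *array* is a function $Z(f,h)$ of an integer $f\ge0$ and an even integer $h\ge2$. We identify it with $\sum Z(f,h)x^f\varepsilon^h$.

To the point $(f,h)$ attach $\phi=f+1$, $\lambda=\log(\phi/h)$, and the solution $x$ of $xp/A=e^\lambda$. In estimates for arrays, functions of $x$ are evaluated at this solution. Put
$$\hat\varepsilon=\frac Ah,\qquad N=\frac x{\hat\varepsilon}=\frac\phi p,\qquad K=hx,\qquad \omega=\frac{\delta^{1/2}}{K^2}.$$
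Lemma 4 gives $m(\phi+h)=H/\hat\varepsilon$ and
$$\phi\delta\asymp\min(\phi,h)\asymp K(1+p),\qquad K\asymp\min(N,h),\qquad K^{-1}\lesssim1+p\lesssim\log h. \tag{7}$$

A *bounded symbol* is a function of $\lambda\in\mathbb R$ that is bounded together with each of its derivatives. A positive function $w_0$ is *regular* if $w_0^\bullet:=d\log w_0/d\lambda$ is a bounded symbol. Regularity is preserved by sums, products and real powers.

By the endpoint expansions of Lemma 4, we have $x^\bullet\asymp\delta$, and $(1+p)p^\bullet$ is a bounded symbol. The same expansions show that all planar series are regular, as are $x,\delta,x^\bullet,p,e^p,A,y,\gamma,\sigma,Q,\chi$.

A *weight* is a function $w=h^\beta w_0(\lambda)$ with $w_0$ regular. Examples are $\phi$, $\hat\varepsilon$, $N$, $K$ and $\omega$.

The reference array is
$$\Omega(f,h)=\frac{e^{\Phi}}{f!}=\operatorname{st}(\phi)\sqrt{\frac\phi{2\pi}}\,\Big(\frac h{eA}\Big)^hx^{-\phi},\qquad \Phi=h\log\frac h{eA}+\phi\log\frac\phi{ex}.$$
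The point $x$ minimises $A^{-h}x^{-\phi}$. So $\log(A^{-h}x^{-\phi})$ is concave in $\phi$, with derivative $-\log x$. Also $(\partial_\phi-\partial_h)\Phi=\log p$, and $p$ decreases in this direction. Hence
$$\Phi(\phi+k,h-k)\le\Phi(\phi,h)+k\log p. \tag{8}$$

Write $Z=\mathcal O(w)$ if, for some $C$,
$$|Z|\le C\,w\,\Omega\,(1+K^{-1})^C\quad(h\ge C),\qquad |Z|\le C\phi^C\Omega\quad(h<C).$$
Call $Z$ *negligible* if $Z=\mathcal O(w)$ for every weight $w$. Call $Z$ *admissible with symbol $w$* if, for some bounded symbol $\mathsf e$,
$$Z=w\,\Omega\,(1+\mathsf e/K)+\mathcal O(w\omega).$$

We need two tail bounds. Take any $\tilde x\in(0,x_c)$, with corresponding values $\tilde A,\tilde\delta$. Then
$$\Omega\lesssim\sqrt\phi\,\Big(\frac h{e\tilde A}\Big)^h\tilde x^{-\phi}\,\min\big(1,C\tilde\delta/\delta\big)^{5h/4}. \tag{9}$$
The bound with $1$ is the minimality of $x$. The other follows from $A\asymp\delta^{5/4}$ and $(x_c/x)^\phi\le C^h$.

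Next, if $Z=\mathcal O(w)$, $h$ is large, $a\ge0$ and $0\le l\le h/2$, then
$$|Z(f-a,h-l)|\lesssim w\,\Omega\,(1+K^{-1})^C(1+a\delta)^C\,x^a\,(eA/h)^l. \tag{10}$$
To see this, apply (9) at $(f-a,h-l)$ with $\tilde x=x$, and let $\phi_1,\delta_1$ refer to that point. Weights change by at most a fixed power of $2\phi/\phi_1$. By (7), $\phi/\phi_1\lesssim1+a\delta\cdot\delta_1/\delta$. For large $h$, the last factor of (9) absorbs the powers of $\delta_1/\delta$.

The *elementary operators*, with their *multipliers* $\mathfrak m$, are:

* multiplication by a planar series $\mathsf c$, with $\mathfrak m=\mathsf c(x)$;
* $\partial$, with $\mathfrak m=\phi/x=p/\hat\varepsilon$;
* $\theta(\varepsilon\partial)$, with $\mathfrak m=\theta(p)$, where $\theta(t)$ is $\cosh\frac t2$, $\cosh t$ or $\frac2t\sinh\frac t2$.

**Lemma 5.** *An elementary operator maps $\mathcal O(w)$ to $\mathcal O(\mathfrak mw)$. It maps admissible arrays with symbol $w$ to admissible arrays with symbol $\mathfrak mw$. For a planar series $\mathsf c$, the array $(\theta(\varepsilon\partial)\mathsf c)_+$ is negligible.*

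*Proof.* Polynomial bounds at bounded $h$ are clearly preserved, so let $h$ be large. Apart from the factor $\phi$ in $(\partial Z)(f,h)=\phi Z(f+1,h)$, the operators are positive combinations of two kinds of steps:

* (I) $Z\mapsto Z(f-a,h)$ with $a\ge-1$. Put $z=|a|\delta$ and $\mathfrak m_1=x^a$.
* (II) $Z\mapsto(\varepsilon\partial)^kZ=\frac{(f+k)!}{f!}Z(f+k,h-k)$ with $k$ even. Put $z=k/(1+p)$ and $\mathfrak m_1=p^k$.

We claim that a step sends $w\Omega(1+\mathsf e/K)$ to
$$\mathfrak m_1w\,\Omega\,\Big[1+\frac{\mathsf e}K+\ell+O\Big(\frac{z(1+z)^C(1+K^{-1})^C}{K^2}\Big)\Big], \tag{11}$$
where, in cases (I) and (II) respectively,
$$\ell=-\frac{a(w_0^\bullet+\frac12)+\frac12a^2x^\bullet}\phi,\qquad \ell=-\frac{k\beta}h+\Big(kw_0^\bullet+\frac{k^2}2p^\bullet\Big)\Big(\frac1\phi+\frac1h\Big).$$

Suppose $z\le cK$. By (7), $\lambda$ and $\log h$ move by $O(z/K)$. Consider the increment of $\log(A^{-h}x^{-\phi})$ in case (I), or of $\Phi$ in case (II), minus $\log\mathfrak m_1$. It is nonpositive. By Taylor's formula it equals the quadratic term of $\ell$, which is $O(z^2/K)$, plus $O(z^3/K^2)$. Since $|e^t-1-t|\le t^2$ for $t\le0$, we get (11).

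Suppose $z>cK$. The error term then absorbs the other terms in the bracket. So it suffices to bound the result of the step by $\mathfrak m_1w\Omega(1+z)^C(1+K^{-1})^C$. In case (I) this is (10), and it is immediate for $a=-1$. In case (II) it follows from (8), because $(\phi+k)/\phi\lesssim1+z/K$ and $h/(h-k)\lesssim1+z^2$. This proves (11).

The same upper bound applies to any array that is $\mathcal O(w)$. The only exceptions are steps (II) with $h-k$ bounded, which may lose a further factor $\delta^{-C}$. This matters only when $p\le1$. In that case $p^k\le(C\delta^{1/4})^k$ absorbs the loss, since $k\ge h-C$ is large.

Now sum over the steps, using
$$\sum_a\mathsf c_ax^a\,z(1+z)^C\lesssim\delta^{1/2}\mathsf c(x),\qquad \sum_k\theta_kp^k\,z(1+z)^C\lesssim\delta^{1/2}\theta(p).$$
The errors add up to $\mathcal O(\mathfrak mw\omega)$. For $i=1,2$, the weighted means of $(a\delta)^i$ and of $(k/(1+p))^i$ are bounded symbols. By (7), so is $K$ times the mean of $\ell$. This proves the first two assertions.

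Finally,
$$[x^f\varepsilon^h]\,\theta(\varepsilon\partial)\mathsf c\lesssim\binom{f+h}hx_c^{-f-h}\le x_c^{-h}x^{-f}\delta^{-h-1}\lesssim\delta^{-1}\big(C\delta^{1/4}/h\big)^h\,\Omega,$$
while every weight is $\gtrsim(\delta/h)^C$. ∎

For nondecreasing sequences indexed by even $h\ge2$, define
$$(\rho_1*\rho_2)(h)=\max\big\{(3/4)^{\min(l,l')}\rho_1(l)\rho_2(l'):\ l,l'\ge2,\ l+l'\le h\big\},$$
with value $0$ at $h=2$. Say that a weight $w$ has *index* $\tau\in\{\pm\frac12\}$ if $w\sqrt\phi\lesssim h^C\delta^{1+\tau}$.

**Lemma 6.** *Suppose $0\le Z_i\le\rho_i(h)\,w_i\Omega\,(1+K^{-1})^C$ for all $h\ge2$, where $w_i$ has index $\tau_i$. Then the product of the two series satisfies*
$$Z_1Z_2\le(\rho_1*\rho_2)(h)\,\big[\mathcal O(h^{-2}\delta^{\tau_1}w_2)+\mathcal O(h^{-2}\delta^{\tau_2}w_1)\big].$$

*Proof.* The bound is clear for bounded $h$. By symmetry, consider the terms $Z_1(a,l)Z_2(f-a,h-l)$ with $l\le h/2$. Choose $\tilde x$ with $\tilde A=A/1.1$. Then $\tilde x\asymp1$, $\tilde\delta\asymp\delta$ and $\log(\tilde x/x)\gtrsim\delta$. By (9),
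$$Z_1(a,l)\lesssim\rho_1(l)\,l^C\,\delta^{1+\tau_1}\Big(\frac{1.1\,l}{eA}\Big)^l\tilde x^{-a}.$$
Multiply by (10) for $Z_2$. The sum $\sum_a(1+a\delta)^C(x/\tilde x)^a$ is $O(\delta^{-1})$. Also $l^C(1.1\,l/h)^l\lesssim h^{-2}(2/3)^l$ for $2\le l\le h/2$. Summing over $l$ gives the claim. ∎

**Lemma 7.** *Let $\rho>0$ be nondecreasing, and put $\rho^\sharp=\max(\rho,\rho*\rho)$. If*
$$\rho(h)\le\rho(h-2)+Ch^{-3/2}(\rho*\rho^\sharp)(h)$$
*for all large $h$, then $\rho$ is bounded.*

*Proof.* Induction gives $\rho(h)\le\Lambda^h$ for some large $\Lambda$.

Now suppose $\rho(h)\lesssim(\frac43\Lambda)^h$ with $\Lambda\ge1$. The same bound then holds for $\rho^\sharp$. Put $\bar\rho(h)=\max_{l\le h}\rho(l)\Lambda^{-l}$. In each product, use the assumed bound on the factor with the smaller argument. This gives first $\rho^\sharp(h)\lesssim\bar\rho(h)\Lambda^h$, and then $(\rho*\rho^\sharp)(h)\lesssim\bar\rho(h-2)\Lambda^h$.

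Hence $\bar\rho(h)\le(1+Ch^{-3/2})\bar\rho(h-2)$, and so $\rho(h)\lesssim\Lambda^h$. Finitely many repetitions bring $\Lambda$ down to $1$. ∎

## 4. The approximate solution

The linearisation of (3) at the planar solution is $E(X,Y)=\mathcal L(X,Y)$, where
$$\mathcal L(X,Y)=\Big(T_0'X+U_0\,D\big(\alpha\mu(x^\kappa X)+sY\big),\ \ D\big(\alpha R_0\,\mu Y+s\,x^\kappa X\big)\Big).$$
The operator $E$ multiplies the two components by $m(f+h)+\kappa$ and $m(f+h)-\nu$ respectively.

The operator $P=E^{-1}\mathcal L$ has nonnegative entries. Its value at a point uses no larger value of $h$ and no larger size. Let $P_<$ be the part of $P$ that uses strictly smaller values of $h$.

### 4.1 The WKB solution

In this subsection $x$ and $\varepsilon$ are free variables. Write $\mathrm{ch}=\cosh\frac p2$ and $\mathrm{sh}=\sinh\frac p2$. For a function $\psi=\varepsilon^\beta\psi_0(x)$, take
$$(X,Y)=\big(\gamma x^{-\kappa},\ 1+\varepsilon\mathsf k\big)\,b\,\psi\,e^{-A/\varepsilon},\qquad b=\sqrt{\frac\varepsilon{2\pi Q}},\qquad \mathsf k=\frac{2\gamma'\mathrm{ch}-S_0'}{4\sigma}. \tag{12}$$
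We claim that, in both components,
$$\frac{\mathcal L(X,Y)}{E(X,Y)}=1+\frac\varepsilon H\,(\xi\partial-m\varepsilon\partial_\varepsilon)\log\psi+O(\varepsilon^2). \tag{13}$$

Up to $O(\varepsilon^2)$, the operators $\mu$ and $\varepsilon D$ act on the amplitude of $\mathsf a\,e^{-A/\varepsilon}$ by
$$\mathsf a\mapsto\mathrm{ch}\,\mathsf a+\varepsilon\big(\tfrac12\mathrm{sh}\,\mathsf a'+\tfrac18\mathrm{ch}\,p'\mathsf a\big),\qquad \mathsf a\mapsto2\,\mathrm{sh}\,\mathsf a+\varepsilon\big(\mathrm{ch}\,\mathsf a'+\tfrac14\mathrm{sh}\,p'\mathsf a\big).$$
The terms of order $1/\varepsilon$ in $\mathcal L-E$ cancel, because $H=m(A+xp)$. By (5), at the next order $\mathcal L-E$ multiplies component $i$ by
$$(\xi\partial-m\varepsilon\partial_\varepsilon)\log(b\psi)+\tfrac12(\xi'+m)+\nu+\zeta_i,$$
where
$$\zeta_1=\tfrac12T_0'+\tfrac12(\gamma s'-\gamma's)\,\mathrm{ch}+\mathsf ks\sigma,\qquad \zeta_2=\tfrac12\alpha R_0'+\tfrac12(\gamma s)'\,\mathrm{ch}-\mathsf ks\sigma .$$
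The choice of $\mathsf k$ makes both equal to $\zeta=\frac12\alpha R_0'+\frac14sS_0'+\frac12\gamma s'\mathrm{ch}$.

Differentiate $\sigma^2=(y-S_0)^2-4R_0$. Use $\xi y'=-\nu y$, equations (5), and $H_p=\alpha R_0\cosh p+\gamma s\,\mathrm{ch}$. This gives
$$\xi\sigma\sigma'=-\nu\sigma^2+2\gamma\,\mathrm{ch}\,\big((R_0s)'-H_pS_0'\big)+2R_0T_0'-2H_pR_0'=-(\nu+2\zeta)\sigma^2 .$$
Since $b^2$ is a constant multiple of $\varepsilon y\sigma/\xi$, all terms not involving $\psi$ cancel. This proves (13).

For $\psi=(\varepsilon y^{-m/\nu})^i(\varepsilon/x)^{l/2}$, the first-order term in (13) equals $-l\varepsilon H_p/(2xH)$.

### 4.2 The corresponding arrays

Define the weights
$$J=\frac{\sqrt{2\pi}\,x}{h\sqrt{\phi\chi}},\qquad w_S=J\,b(x,\hat\varepsilon),\qquad w_U=\gamma x^{-\kappa}w_S .$$
Both $w_U$ and $w_S$ have index $\frac12$. With $\widetilde{\operatorname{st}}(t)=\sqrt{2\pi}\,(t/e)^t/\Gamma(t+\frac12)$, put
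$$u^*=(u_U^*,u_S^*)=\big(w_U\Omega\operatorname{st}(N)^\kappa,\ \ w_S\Omega\,\widetilde{\operatorname{st}}(N)^\kappa\big).$$

**Proposition 8.** *For $i,l\in\{0,1\}$ there are pairs of positive admissible arrays*
$$u^{il}=(1+o(1))\,(\hat\varepsilon y^{-m/\nu})^i\,(N+1)^{-l/2}\,u^*$$
*such that, componentwise and for large $h$,*
$$|Pu^{i0}-u^{i0}|\le\big[o(1)(N+1)^{-3/2}+C\delta^{1/2}h^{-2}\big]\,u^{i0}, \tag{14}$$
$$Pu^{i1}-u^{i1}\le\big[-c(N+1)^{-3/2}+C\delta^{1/2}h^{-2}\big]\,u^{i0}, \tag{15}$$
$$P_<u^{i0}\ge c\,\delta^{1/2}\,u^{i0}. \tag{16}$$
*Here $o(1)\to0$ as $h\to\infty$, uniformly in $f$. The factor $1+o(1)$ is bounded above and below for all $h$.*

*Proof.* **Step 1: construction.** Fix $x_0\in(0,x_c)$ and a short arc of the circle $|x|=x_0$ through $x_0$. To an amplitude $\varepsilon^\beta\mathsf a(x)$ associate
$$\mathcal I(f,h)=\frac{\Gamma(h-\beta)}{2\pi\mathrm i}\int\mathsf a\,A^{\beta-h}x^{-f-1}\,dx .$$
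Let $h\to\infty$, with the saddle point equal to $x_0+O(1/h)$. The map $\varepsilon^\beta\mathsf a\,e^{-A/\varepsilon}\mapsto\mathcal I$ commutes with $x$, $\varepsilon$ and $\varepsilon\partial_\varepsilon$. By integration by parts, it commutes with $\partial$ up to a relatively exponentially small error.

With $\tilde{\mathsf a}=x\,\mathsf aA^\beta$, the saddle-point method gives
$$\mathcal I=J\hat\varepsilon^\beta\mathsf a\,\Omega\,\Big[1+\frac{\mathsf e_*(\lambda)}K+\frac{\beta(\beta+1)}{2h}-\frac{\tilde{\mathsf a}_{\lambda\lambda}-\tilde{\mathsf a}_\lambda}{2\phi\,x^\bullet\,\tilde{\mathsf a}}+O(h^{-2})\Big], \tag{17}$$
where $\mathsf e_*$ does not depend on the amplitude.

Apply this to the leading amplitudes of (12), with $\psi=(\varepsilon y^{-m/\nu})^i(\varepsilon/x)^{l/2}$. For each component, let $\mathsf e$ be $K$ times the sum of the third and fourth terms in the bracket. For the $S$-component, add $A(x\mathsf k-\kappa/8)$ to $\mathsf e$.

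By (7) and Lemma 4, these two functions $\mathsf e$ are bounded symbols and tend to $0$ as $\lambda\to-\infty$. Therefore $\mathsf e/(K+\delta)\to0$ uniformly as $h\to\infty$. Set
$$u^{il}=\Big(1+\frac{\mathsf e}{K+\delta}\Big)(\hat\varepsilon y^{-m/\nu})^i(N+1)^{-l/2}u^*,$$
omitting the first factor for small $h$. We have $1/N=A/K$ and
$$\operatorname{st}(N)=1-\frac1{12N}+O(N^{-2}),\qquad \widetilde{\operatorname{st}}(N)=1+\frac1{24N}+O(N^{-2}).$$
So $u^{il}$ is admissible. Its two-term expansion is that of the transform of (12), up to a factor $1+\mathsf e_1(\lambda)/K$ common to both components.

**Step 2: large $N$.** Write $T_0'X=\partial(T_0X)-T_0\partial X$. Then $\mathcal L$ is a linear combination of compositions of elementary operators. By Lemma 5, each term of $\mathcal Lu^{il}$ is admissible, and its symbol is at most a constant times that of $Eu^{il}$.

The coefficients in these two-term expansions are functions of $\lambda$ alone. They can therefore be identified at fixed $\lambda$, as $h\to\infty$. There each step commutes with the transform $\mathcal I$, and the sums over steps converge locally uniformly with all derivatives. A common factor $1+\mathsf e_1/K$ changes the relative residual only by $O(h^{-2})$.

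So the coefficients are those of (13), while the error bound comes from Lemma 5. Uniformly for $N\ge1$,
$$\frac{Pu^{il}}{u^{il}}=1-\frac{l\,H_p}{2NH}+O(\omega). \tag{18}$$
Note that $H_p/H\ge\frac12$ and $\omega\lesssim N^{-2}+\delta^{1/2}h^{-2}$.

**Step 3: bounded $N$.** Let $j=f+h$ and $L=\kappa\log(j/A_0)$. By Lemma 4,
$$(j+1)\hat\varepsilon=A+xp=A_0-\kappa x+O(x^2),\qquad p=L-\kappa\log N+O(j^{-1}\log j).$$
Since $\Phi=-(j+1)\log(e\hat\varepsilon)+\phi\log p$, it follows that
$$\Phi=(j+1)\log\frac{j+1}{eA_0}+\phi\log L-\kappa N\log\frac Ne+o(1).$$
Also $N=f/L+o(1)$ and $w_S\sim\sqrt\nu\,\hat\varepsilon^{3/2}/(L\sqrt j)$. Put
$$\Xi(j)=\sqrt\nu\,(2\pi)^{(\kappa-1)/2}\,\Gamma(j-\tfrac12)\,A_0^{1/2-j}.$$
Say that an array has *profile* $(\beta,G)$, with $G$ continuous, if it is $\mathcal O(w)$ for some $w$ and equals
$$\Xi(j+\beta)\,\frac{L^f}{f!}\,\big(G(f/L)+o(1)\big)$$
uniformly for bounded $f/L$. The formulas above show that $u_U^*$ and $u_S^*$ have the respective profiles
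$$\big(\tfrac\kappa2,\ \Gamma(t+1)^{-\kappa}\big),\qquad \big(0,\ \Gamma(t+\tfrac12)^{-\kappa}\big). \tag{19}$$

The operators transform a profile $(\beta,G)$ as follows.

| operator | new $\beta$ | new $G(t)$ |
|---|---|---|
| $x$ | $\beta-1$ | $tG(t)$ |
| $E$ | $\beta+1$ | $\frac\kappa2G(t)$ |
| $\mu$ | $\beta+\frac\kappa2$ | $\frac12G(t+\frac12)$ |
| $D$ | $\beta+1+\frac\kappa2$ | $G(t+\frac12)$ |
| $\cosh(\varepsilon\partial)$ | $\beta+\kappa$ | $\frac12G(t+1)$ |

For example, $\mu$ produces the Poisson sum
$$\sum_{k\text{ even}}\frac{(L/2)^k}{k!}\,G\Big(\frac{f+k}L\Big)=\tfrac12e^{L/2}\Big(G\big(\tfrac fL+\tfrac12\big)+o(1)\Big).$$
Terms with $k>CL$ can be discarded by (8).

Consider the operator
$$(X,Y)\mapsto\big(D\mu(xX),\,D(x\,\mu Y)\big)\quad(\kappa=1),\qquad (X,Y)\mapsto\big(DY,\,D(x^2X)\big)\quad(\kappa=2).$$
It differs from $\mathcal L$ by terms of relative symbol $O(xp)=O(j^{-1}\log j)$. These contribute $o(1)$, by Lemma 5 and (7). The table and $\Gamma(t+1)=t\,\Gamma(t)$ now give
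$$\frac{Pu^{il}}{u^{il}}=\Big(\frac{N+1}{N+1+1/\kappa}\Big)^{l/2}+o(1). \tag{20}$$
Together, (18) and (20) prove (14) and (15).

**Step 4: proof of (16).** Suppose $p\le1$. In $\mathcal L$, keep only the term $\partial(\varepsilon\partial)^2/24$ of $D$. By (11) with $k=2$, it contributes at least $cp^2u^{i0}$ to $P_<u^{i0}$, and $p^2\asymp\delta^{1/2}$.

Suppose $p\ge1$. The operator $P-P_<$ is obtained by replacing $\mu$ with $1$ and $D$ with $\partial$. Its relative symbol is
$$\frac{p\,(\alpha R_0+\gamma s)}H\le\frac p{2\sinh(p/2)}\le0.96 .$$
This settles the case of large $N$. For bounded $N$, all terms of $P-P_<$ have relative symbol $O(xp)$, and so contribute $o(1)$. ∎

## 5. Fixed genus

Let $r=(U_+,S_+)$. A *state* is a choice of component and a point $(f,h)$ whose size lies in $(\frac d2-1)\mathbb Z$. The pair $r$ is supported on states, and the value of $P$ at a state uses only states.

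**Lemma 9.** *For fixed $h$, the ratio $r/u^*$ tends to a limit $c_h$ as $f\to\infty$ through states. The limit is the same for both components, and $c_h\to c_\infty\in(0,\infty)$ as $h\to\infty$.*

*Proof.* We show by induction on $g\ge1$ that $R_g$ and $S_g$ are, up to monomial factors, analytic in a $\Delta$-domain in $x^\Pi$, and that there
$$R_g/\gamma\sim S_g\sim a_g\,\delta^{(1-5g)/2},\qquad a_g>0. \tag{21}$$

The coefficient of $\varepsilon^{2g}$ in (3) is a first-order linear system for $(R_g,S_g)$, with a source built from lower genera. In the unknowns $Z_g^\pm=\frac12(R_g/\gamma\pm S_g)$, its derivative terms are
$$\Delta_\pm\,(Z_g^\pm)',\qquad \Delta_\pm=mx-\alpha R_0\mp\gamma s .$$
The other coefficients are $O(\delta^{-1/2})$. When $S$ is absent, use only $Z_g^+=R_g/\gamma$.

By (5), $\Delta_+$ is positive on $(0,x_c)$ and is $\asymp\sqrt\delta$ near $x_c$. By positivity of coefficients, $\Delta_+\Delta_-\neq0$ for $0<|x|\le x_c$ unless $x^\Pi=x_c^\Pi$. The series converge near $0$, since maps of fixed genus are only exponentially many. So the system provides the analytic continuation.

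In the variable $\sqrt\delta$, the system is Fuchsian at $x_c$. Its residue matrix is independent of $g$ and has zero second row. Differentiating (5) shows that $(R_0',S_0')$ solves the homogeneous system with $2g$ replaced by $1$. This solution has order $\delta^{-1/2}$.

Hence the exponents are $-1$ and $0$, and $R_0'/\gamma\sim S_0'$. So the differentiated form of (21) holds for $g=0$, with some $a_0<0$.

By induction, the source is $O(\delta^{-5g/2})$. The leading part of its $+$ component is the derivative of
$$c_1(Z_{g-1}^+)''+c_2\sum_{0<l<g}Z_l^+Z_{g-l}^+,$$
where $Z_0^+$ stands for $a_0\sqrt\delta$. Here $c_1$ is the value of $\alpha R_0/6+\gamma s/24$ at $x_c$, and $c_2>0$. All other terms are smaller by a factor $O(\delta^{1/2})$.

Since $1-5g<-1$, variation of constants shows that $\Delta_+Z_g^+$ is asymptotic to the last display, and that $Z_g^-=o(Z_g^+)$.

Write $A\sim A_*\delta^{5/4}$, so that $p\sim\frac54A_*\delta^{1/4}/x_c$. Expanding $H=m(A+xp)$ in $p$ gives $\Delta_+\sim c_1p^2$. We obtain (21), with the Painlevé I recursion
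$$a_g=4A_*^{-2}\big(g-\tfrac45\big)\big(g-\tfrac65\big)a_{g-1}+c_3\sum_{0<l<g}a_la_{g-l},\qquad c_3>0 .$$
The sequence
$$\rho(2g)=\frac{a_g\,(A_*/2)^{2g}}{\Gamma(g+\frac15)\Gamma(g-\frac15)}$$
is increasing. It satisfies the hypothesis of Lemma 7, because $\Gamma(l)\Gamma(g-l)/\Gamma(g)\lesssim(l/g)^l$ for $l\le g/2$. Hence it converges, and $a_g\sim C\,\Gamma(2g-\frac12)A_*^{-2g}$.

For $h=2g$ fixed, the transfer theorem [FS, Ch. VI] gives
$$[x^f]S_g\sim\frac{\Pi\,a_g\,x_c^{-f}f^{5h/4-3/2}}{\Gamma(\frac{5h}4-\frac12)} .$$
On the other hand $\delta\sim5h/(4f)$, so
$$u_S^*\sim C'\,x_c^{-f}f^{-3/2}\Big(\frac h{eA_*}\Big)^h\Big(\frac{4ef}{5h}\Big)^{5h/4},$$
with $C'$ independent of $h$. For the $U$-component, both expressions are multiplied by $\gamma(x_c)x_c^{-\kappa}$. So $c_h$ exists, and Stirling's formula shows that it has a positive finite limit. ∎

## 6. Comparison

**Proposition 10.** *As $h\to\infty$, $r/u^*\to c_\infty$ uniformly over states.*

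*Proof.* **Step 1: barriers.** Write $u=u^{00}$. For small $\eta>0$ and $i\in\{0,1\}$, put
$$u_i^\pm=(1\mp\eta h^{-1/4})\,u^{i0}\pm\eta\,u^{i1}=(1+O(\eta))\,u^{i0}.$$
Since $P$ never uses larger values of $h$, (16) gives
$$P(h^{-1/4}u^{i0})\ge h^{-1/4}Pu^{i0}+c\,\delta^{1/2}h^{-5/4}u^{i0}.$$
Combining this with (14) and (15), we get, for $h>h_0(\eta)$,
$$\pm(u_i^\pm-Pu_i^\pm)\ge c\,\eta\,\delta^{1/2}h^{-5/4}\,u^{i0}. \tag{22}$$

This yields a maximum principle on states: if $Z\ge0$ for $h\le h_0$ and $Z\ge PZ$ for $h>h_0$, then $Z\ge0$. Indeed, the states of bounded size form a finite set that is closed under $P$. A negative minimum of $Z/u_0^+$ on such a set would contradict $Pu_0^+<u_0^+$.

**Step 2: the nonlinear terms.** Fix a small $\eta$. Let $\rho(h)$ be the larger of $1$ and the supremum of $r/u_0^+$ over states of genus at most $h/2$. It is finite by Lemma 9.

Equations (3) read $r=Pr+\mathcal N$ with $\mathcal N\ge0$. By Lemma 5, up to negligible arrays,
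$$E\mathcal N=\Big(U_+(DT)_++\tfrac\alpha2U_0D(S_+^2),\ \ \alpha D\big(xU_+(\mu S)_+\big)\Big).$$
We have $\gamma\,\mathrm{ch}\asymp1$, $H\asymp\sigma$ and $w_U\asymp w_S/\gamma$. Lemmas 5 and 6 show that the factors satisfy the hypothesis of Lemma 6, up to constants, with the following data.

| factor | sequence | weight | index |
|---|---|---|---|
| $U_+$, and $(\mu S)_+$ when $\kappa=1$ | $\rho$ | $w_U$ | $\frac12$ |
| $S_+$ | $\rho$ | $w_S$ | $\frac12$ |
| $(DT)_+$ | $\rho^\sharp$ | $(\phi+h)w_U$ | $-\frac12$ |

A nondecreasing sequence can be carried through Lemma 5, because the operators never use larger values of $h$. For the finitely many small values of $h$, the required bounds follow from (21).

Apply Lemma 6, using $\phi+h\gtrsim1/\delta$. Each component of $E\mathcal N$ is at most
$$(\rho*\rho^\sharp)(h)\;\mathcal O\big(h^{-2}\delta^{1/2}(\phi+h)\,w\big),$$
with $w=w_U$ or $w_S$ respectively. By (7), $w\Omega(1+K^{-1})^C\lesssim u\,(\log h)^{C'}$. Hence, for large $h$,
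$$\mathcal N\lesssim(\rho*\rho^\sharp)(h)\,\delta^{1/2}h^{-3/2}\,u. \tag{23}$$

**Step 3: $\rho$ is bounded.** Fix a large $h$. Among states with this $h$ and bounded size, choose one where $r/u_0^+$ takes its maximum $\varrho$. Suppose $\varrho>\rho(h-2)$. At that state,
$$\varrho\,u_0^+\le\varrho\,Pu_0^+-\big(\varrho-\rho(h-2)\big)P_<u_0^++\mathcal N .$$
Now use (22), (16) and (23). The factors $\delta^{1/2}$ cancel, leaving
$$\varrho\le\rho(h-2)+Ch^{-3/2}(\rho*\rho^\sharp)(h).$$
The bound on the size was arbitrary, so $\rho(h)$ satisfies the same inequality. By Lemma 7, $\rho$ is bounded. Thus $\mathcal N\lesssim\delta^{1/2}h^{-3/2}u$.

**Step 4: convergence.** Let $\eta$ be arbitrarily small. By Lemma 9, there is $h_1$ such that $\limsup_{f\to\infty}|r/u-c_\infty|<\eta$ for each $h\ge h_1$.

Let $\tilde r=r$ for $h\ge h_1$, and $\tilde r=c_\infty u$ on the states with $h<h_1$. The difference $r-\tilde r$ is negligible. So for large $h$,
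$$|\tilde r-P\tilde r|\le C_\eta\,\delta^{1/2}h^{-3/2}u .$$
Consider the two pairs of arrays
$$(c_\infty+C\eta)\,u_0^+-\tilde r+C_1u_1^+,\qquad \tilde r-(c_\infty-C\eta)\,u_0^-+C_1u_1^+,$$
with $C$ large and independent of $\eta$, and $C_1\ge0$. By (22), both satisfy $Z\ge PZ$ for $h>h_0$, if $h_0$ is large enough.

For $h\le h_0$ and $C_1=0$, both are nonnegative outside a finite set of states. So both are nonnegative for all $h\le h_0$ once $C_1$ is large. By the maximum principle, they are nonnegative everywhere.

Finally, $u_1^+/u\lesssim\hat\varepsilon\lesssim1/h$. Therefore
$$\limsup_{h\to\infty}\ \sup_f\,|r/u-c_\infty|=O(\eta).$$
Let $\eta\to0$. ∎

## 7. Proof of the theorems

### Theorem 1, up to the constant

Divide (4) by $x^\kappa$ and take the coefficient at $f=v-\kappa$, $h=2g$. We claim that, uniformly,
$$n(n+1)\,[x^v\varepsilon^h]F\sim c_\infty\,(H/\sigma)^2\,u_U^*. \tag{24}$$

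For $\kappa=2$ we have $H=\sigma$, and (24) is Proposition 10.

For $\kappa=1$, the nonlinear terms are $\mathcal O(h^{-2}w_U)$ by Lemmas 5 and 6, as in Step 2 above. The linear part is the positive operator
$$(X,Y)\mapsto\big(\tfrac12R_0+S_0^2\big)X+U_0\big(\tfrac12\cosh(\varepsilon\partial)(xX)+2S_0\,\mu Y\big).$$
The contribution of bounded genus is negligible, so Proposition 10 lets us replace $r$ by $c_\infty u$. Applied to $u$, the operator gives an admissible array with symbol
$$(S_0+\gamma\,\mathrm{ch})^2w_U=(H/\sigma)^2w_U .$$
This proves (24) as $N\to\infty$. For bounded $N$, only $\frac12\cosh(\varepsilon\partial)(xX)$ matters. By the table of profiles it gives $(\frac14+o(1))u_U^*$, while $H/\sigma\to\frac12$. So (24) holds in all cases.

Now $n\sim H/\hat\varepsilon$, and
$$J\Omega\sim\frac{\operatorname{st}(\phi)\,\Gamma(h)\,A^{-h}x^{-f}}{\sqrt{2\pi h\chi}},\qquad \frac{\gamma}{\sigma^2\sqrt{2\pi Q}}=\pi B .$$
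Therefore
$$[x^v\varepsilon^h]F\sim\pi c_\infty\,\frac{B\,\Gamma(h-\frac52)\,A^{5/2-h}\,x^{-v}}{\sqrt{2\pi h\chi}}\,\operatorname{st}(\phi)\operatorname{st}(N)^\kappa. \tag{25}$$
It remains to show that $\pi c_\infty=1/\nu$.

### The constant

Fix $n$ large, so that $j=f+h=n/m+2-\kappa$ is fixed, and sum over the genus. For $f\le CL$, (24) and (19) show that the summand is asymptotic to
$$c_\infty\Big(\frac\kappa{2n}\Big)^2\,\Xi\big(j+\tfrac\kappa2\big)\,\frac{L^f}{f!\,\Gamma(1+f/L)^\kappa}.$$
The terms with $f>CL$ are negligible by (8) and (24). Those of bounded genus grow only exponentially.

The variable $f$ has fixed parity, and the sum concentrates at $f\sim L$. Since $e^L\sim(2n/\kappa)^\kappa$,
$$\sum_g\frac{\kappa\,\mathcal M(n,g)}{2n}\sim\frac{c_\infty}2\;\Xi\Big(\frac nm+\frac\kappa2\Big).$$

The left side is the number of connected gluings of $q=2n/d$ labelled polygons, divided by $(d/\kappa)^qq!$. The total number of gluings is $(2n-1)!!$ for $\kappa=1$. For $\kappa=2$, where gluings must respect the colours of the corners, it is $n!$.

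A uniform gluing is connected with probability tending to $1$, by the standard union bound over subsets of the polygons. By Stirling's formula, the left side is therefore asymptotic to
$$\sqrt{\frac d{2\pi n}}\,\Big(\frac{2n}e\Big)^{n/m}\quad(\kappa=1),\qquad \sqrt{\frac d2}\,\Big(\frac ne\Big)^{n/m}\quad(\kappa=2).$$
In both cases this is asymptotic to $\Xi(\frac nm+\frac\kappa2)/(2\pi\nu)$. Hence $c_\infty=1/(\pi\nu)$. Multiplying (25) by $2n/\kappa$ proves Theorem 1. ∎

### Theorem 2

Fix $x_0\in(0,x_c)$. Multiply (25) by $x_0^v$ and sum over $v$, which runs through one residue class modulo $\Pi$. We have
$$A(x)^{-h}(x_0/x)^{\phi}=A(x_0)^{-h}e^{-hI(\phi/h)}.$$
Here $I$ is strictly convex, with $I'=\log(x/x_0)$ and $I''=1/\chi$. Its minimum is $0$, attained where $x=x_0$.

Apart from $\Gamma(h-\frac52)$, the remaining factors are polynomially bounded in $\phi+h$. Laplace's method therefore applies. The Gaussian sum contributes $\sqrt{2\pi h\chi}/\Pi$, so
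$$F_g(x_0)\sim\frac1{\nu\Pi}\,B(x_0)\,\Gamma(2g-\tfrac52)\,A(x_0)^{5/2-2g}.$$
Finally, $1/(\nu\Pi)=\iota$. ∎

## References

* [BC] E. Bender, E. R. Canfield, *The asymptotic number of rooted maps on a surface*, J. Combin. Theory Ser. A 43 (1986).
* [BEG] G. Borot, B. Eynard, A. Giacchetto, *The factorial growth of topological recursion*, arXiv preprint (2024).
* [BGH] A. Barhoumi, R. Gharakhloo, N. Hayford, *Universal asymptotics and exact enumeration of Eulerian maps*, arXiv:2607.14342.
* [BGM] P. Bleher, R. Gharakhloo, K. McLaughlin, *Phase diagram and topological expansion in the complex quartic random matrix model*, arXiv:2112.09412.
* [BIZ] D. Bessis, C. Itzykson, J.-B. Zuber, *Quantum field theory techniques in graphical enumeration*, Adv. Appl. Math. 1 (1980).
* [BL1] T. Budzinski, B. Louf, *Local limits of uniform triangulations in high genus*, Invent. Math. 223 (2021).
* [BL2] T. Budzinski, B. Louf, *Local limits of bipartite maps with prescribed face degrees in high genus*, arXiv:2012.05813.
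* [CP] S. Chmutov, B. Pittel, *On a surface formed by randomly gluing together polygonal discs*, Adv. Appl. Math. 73 (2016).
* [D] F. David, *Phases of the large-N matrix model and non-perturbative effects in 2D gravity*, Nuclear Phys. B 348 (1991).
* [EFLW] A. Elvey Price, W. Fang, B. Louf, M. Wallner, *Bivariate asymptotics via random walks: application to large genus maps*, arXiv:2506.06924.
* [FS] P. Flajolet, R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press, 2009.
* [G1] Z. Gao, *The number of degree restricted maps on general surfaces*, Discrete Math. 123 (1993).
* [G2] Z. Gao, *The genus distribution of cubic graphs and asymptotic number of rooted cubic maps with high genus*, arXiv:2208.04801.
* [Ga] A. Gamburd, *Poisson–Dirichlet distribution for random Belyi surfaces*, Ann. Probab. 34 (2006).
* [GXYZ] E. Garcia-Failde, J. Xu, D. Yang, D. Zagier, *On enumeration of b-angulations of surfaces from an integrability perspective*, arXiv:2604.26354.
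* [MSW] M. Mariño, R. Schiappa, M. Weiss, *Nonperturbative effects and the large-order behavior of matrix models and topological strings*, Commun. Number Theory Phys. 2 (2008).
* [W+] Q. Wang, Z. Li, B. Qiu, S. Wang, Y. Zhong, K. Chen, R. Xia, *Uniform large-genus asymptotics of Weil–Petersson volumes*, arXiv:2610.35492.
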